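\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\cH{\mathcal H}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\dd{\,{\rm d}}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator*{\osc}{osc}

\title[Generic nonlocal free boundaries]{Generic regularity in nonlocal obstacle problems: An index function approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the analogue of Schaeffer's conjecture for the obstacle problem driven by an arbitrary even kernel comparable to $|h|^{-n-2s}$. Generic regularity of nonlocal free boundaries has so far been obtained for the fractional Laplacian, through monotonicity formulas that general kernels lack. We show that, as the obstacle is shifted vertically, all the contact sets are superlevel sets of one semiconcave function, and that every degenerate free boundary point is a critical point of it. Hence, for almost every shift, the free boundary has finite $(n-1)$-dimensional measure and its degenerate part has zero $(n-2)$-dimensional measure. This proves the conjecture in the plane for all bounded measurable kernels and all $s\in(0,1)$. For twice differentiable kernels of small order we prove it in every dimension, using affine perturbations. Finally, we construct a compound Poisson process in $\R^3$ and a smooth obstacle for which vertical shifts do not remove the critical points.
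\end{abstract}
\maketitle

{\textbf{AMS subject classification}}: 35R35, 47G20, 60G40, 60G51.
\tableofcontents

\section{Introduction}

The value of optimally stopping a L\'evy process with generator $-L$ and reward $\psi$ solves the obstacle problem
\begin{equation}\label{obst}
\min\{Lu,\ u-\psi\}=0\quad\text{in }\R^n,\qquad u(x)\to0\quad\text{as }|x|\to\infty .
\end{equation}
Such equations describe perpetual American options in jump models, as well as equilibria of particles with long-range repulsion. The optimal rule is to stop on the contact set $\{u=\psi\}$, so the main object of interest is its boundary, the \emph{free boundary}. We consider the standard class of elliptic operators of order $2s$:
\begin{equation}\label{kernel}
\begin{gathered}
Lu(x)={\rm p.v.}\int_{\R^n}\big(u(x)-u(x+h)\big)K(h)\dd h,\\
K(h)=K(-h),\qquad \lambda|h|^{-n-2s}\le K(h)\le\Lambda|h|^{-n-2s}.
\end{gathered}
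\end{equation}

For these operators the free boundary splits into \emph{regular} points, near which it is a $C^{1,\alpha}$ hypersurface, and \emph{degenerate} points \cite{CRS,RW}. The degenerate set can have infinite $(n-1)$-dimensional measure, even for smooth obstacles \cite{FR21}. Following Schaeffer's conjecture for the Laplacian \cite{Sc}, one expects it to be empty for generic data.

The known results of this type for nonlocal operators concern $(-\Delta)^s$. They use the extension to a local equation and Almgren's frequency formula to classify the degenerate points. Neither tool exists for the class \eqref{kernel}, where, to our knowledge, no generic regularity theorem is available. This paper gives an approach that needs no such classification.

\subsection{Our work and contributions}
The starting point is an idea of Dianetti, Ferrari and Xu \cite{DFX}. By adding an entropy term to a stopping problem, they embed it in a continuum of stopping problems that differ by a constant reward. The free boundaries of these problems then assemble into the graph of one globally defined function. They use that graph to design learning algorithms. We use it to study the individual free boundaries, which are its level sets.

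Let $\Gamma_a$ be the free boundary for the obstacle $\varphi-a$, and let $\Deg_a$ be its degenerate part. In our setting the global function is the \emph{index}
\[
\gamma(x)=\inf_\tau\frac{\varphi(x)-\E[\varphi(x+X_\tau);\,\tau<\infty]}{\P(\tau=\infty)},
\]
where $\tau$ ranges over a suitable class of stopping times. The contact set for $\varphi-a$ is $\{\gamma\ge a\}$. For $\varphi\in C^4_c$, we prove the following (see Theorems \ref{thmA} and \ref{thmB} for the formal statements).
\begin{itemize}
\item The index is semiconcave, and every degenerate point is a critical point of it.
\item For every kernel \eqref{kernel} and almost every $a$, one has $\cH^{n-1}(\Gamma_a)<\infty$ and $\cH^{n-2}(\Deg_a)=0$. In the plane, \emph{every} free boundary point is regular, for all $a$ outside a closed null set.
\item If $K$ is twice differentiable and $s\le c_n\lambda/\Lambda$, then in \emph{every dimension} the obstacle $\varphi-a-p\cdot x$ produces only regular points, for $(a,p)$ outside a closed null set.
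\end{itemize}

We do not settle the case $n\ge3$ for arbitrary kernels and orders, where we obtain only the bound on $\Deg_a$. Proposition \ref{example} shows that, for vertical shifts, no argument valid for all L\'evy processes can go beyond the plane.

\subsection{Related literature}
Three lines of research are relevant.

\smallskip\noindent{\bf Nonlocal obstacle problems.}
Regular points were analyzed in \cite{CSS} for $(-\Delta)^s$, in \cite{CRS,AR} for homogeneous kernels, and by Ros-Oton and Weidner \cite{RW} for the whole class \eqref{kernel}. We rely on two results of \cite{RW}, recalled in Theorem \ref{known}. Structure theorems for degenerate points, such as \cite{GP,BFR}, are specific to the fractional Laplacian.

\smallskip\noindent{\bf Generic regularity.}
For the Laplacian, Schaeffer's conjecture was proved by Monneau \cite{Mo} for $n=2$ and by Figalli, Ros-Oton and Serra \cite{FRS} for $n\le4$; see \cite{Ki} for $n=5$. The closest work to ours is that of Fern\'andez-Real and Ros-Oton \cite{FR21}, who initiated the study of the family $\varphi-a$ for $(-\Delta)^s$ and obtained full regularity for $n=1$. Dimensions $n\le3$ were reached in \cite{FT} for the Signorini problem, and by Carducci and Colombo \cite{CC} for $(-\Delta)^s$ with any $s$. For that one operator, \cite{CC} goes one dimension further than Theorem \ref{thmA}. We share with these papers the strategy of separating the free boundaries of a monotone family and then using a covering argument. Here the separation comes from semiconcavity rather than from a blow-up analysis.

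\smallskip\noindent{\bf Indices and Sard-type theorems.}
The function $\gamma$ is an undiscounted Gittins index \cite{Gi,Wi}; see \cite{KM} for L\'evy processes and \cite{BE} for a general representation theorem. Its second order bound is obtained by using one stopping rule from nearby initial points, as in the semiconvexity estimates of \cite{DFX}. The additional difficulty is that the denominator $\P(\tau=\infty)$ can be arbitrarily small. Lemma \ref{sard} is a form of Sard's theorem for $C^{1,1}$ functions (cf.\ \cite{Ba}), and Section \ref{sec:ex} uses the classical counterexamples \cite{Wh,Gr}.

\subsection{Outline of the paper}
Section \ref{sec:index} constructs the index. Section \ref{sec:A} treats measurable kernels, and Section \ref{sec:B} treats operators of small order. Section \ref{sec:ex} contains the three-dimensional example. Appendices \ref{appA} and \ref{appB} prove a covering lemma and two kernel estimates.

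\subsection{General notation}
We write $B_r(x)$ for open balls, $B_r:=B_r(0)$, and $\cH^d$ for Hausdorff measure. The space $C^{1+s}$ consists of bounded functions with bounded, $s$-H\"older gradient. We set $k(y):=(1+|y|)^{-n-2s}$, and $Tf(x):=f(0)+\nabla f(0)\cdot x$. The positive constants $c,C$ may change from line to line.

\section{The obstacle problem and its index function}\label{sec:index}

\begin{assumption}\label{assA}
We require the following.
\begin{enumerate}
\item $s\in(0,1)$, $n>2s$, and $K$ is a measurable kernel satisfying \eqref{kernel}, with $\lambda>0$.
\item $\varphi\in C_c^4(B_R)$ for some $R\ge1$, and $\max\varphi>0$.
\end{enumerate}
\end{assumption}

Let $X$ be the L\'evy process with generator $-L$ and $X_0=0$. The symbol of $L$ is comparable to $|\xi|^{2s}$, and $n>2s$. So, for $0\le\zeta\in C_c^\infty$, the potential $G\zeta(y):=\E\int_0^\infty\zeta(y+X_t)\dd t$ is the Fourier transform of an integrable function. It is therefore bounded and vanishes at infinity. This has three consequences:
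\begin{itemize}
\item $X$ is transient, that is, $|X_t|\to\infty$ a.s.;
\item the probability that $y+X$ ever enters a given ball tends to $0$ as $|y|\to\infty$;
\item $Gk$ is bounded, since $k$ is dominated by a summable combination of translates of $\zeta$.
\end{itemize}

If $\{\psi>0\}$ is bounded and nonempty, the solution of \eqref{obst} is the least nonnegative supersolution above $\psi$ (see \cite{CRS} or \cite[Chapter 4]{FR24}). It is positive and depends only on $\psi^+$, and its contact set lies in $\{\psi>0\}$. We use the following known results.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{RW}}]\label{known}
Let $L$ satisfy \eqref{kernel}.
\begin{enumerate}
\item If $\psi\in C_c^3(\R^n)$ and $u$ solves \eqref{obst}, then $\|u\|_{C^{1+s}}\le C\|\psi\|_{C^3}$. There is $\alpha>0$ such that every free boundary point $x_0$ satisfies one of the following, for all $r\in(0,1)$:
\[
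cr^{1+s}\le\sup_{B_r(x_0)}(u-\psi)\le Cr^{1+s}\qquad\text{or}\qquad\sup_{B_r(x_0)}(u-\psi)\le Cr^{1+s+\alpha}.
\]
The point is called regular in the first case and degenerate in the second. The regular points form a relatively open $C^{1,\alpha}$ hypersurface.
\item Let $B$ be a ball. The mean exit time $v$ from $B$, which solves $Lv=1$ in $B$ and $v=0$ outside, satisfies $v\ge c\,{\rm dist}(\cdot,\partial B)^s$ in $B$.
\end{enumerate}
\end{theorem}

We adopt the convention $v(x+X_\infty):=0$. Since $1+s>2s$, the function $Lv$ is continuous for $v\in C^{1+s}$. If also $v$ vanishes at infinity, and either $Lv\ge0$ or $|Lv|\le Ck$, then mollification and transience give Dynkin's formula
\begin{equation}\label{dynkin}
v(x)=\E\,v(x+X_\tau)+\E\int_0^\tau Lv(x+X_t)\dd t
\end{equation}
for all stopping times $\tau\le\infty$. Applied to the solution of \eqref{obst}, it yields
\begin{equation}\label{value}
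u(x)=\sup_\tau\E\big[\psi(x+X_\tau);\,\tau<\infty\big],
\end{equation}
and shows that the first entry time into the contact set is optimal.

For $0<a<\max\varphi$, let $u_a$ be the solution with obstacle $\varphi-a$. Theorem \ref{known} applies to it, because $\varphi-a$ can be cut off outside $B_R$ without changing its positive part. For $a\ge\max\varphi$ put $u_a:=0$. Then \eqref{value} holds for all $a>0$, and $\|u_a-u_b\|_\infty\le|a-b|$. Set
\[
w_a:=u_a-\varphi+a,\qquad\cS_a:=\{w_a=0\}\subset B_R,\qquad\Gamma_a:=\partial\cS_a .
\]

\subsection{An escape estimate}
Write $\pi_\tau:=\P(\tau=\infty)$. The next lemma says that a rule which stops only in a bounded set cannot wait without giving the process a proportional chance to escape.

\begin{lemma}\label{escape}
There is $C=C(K,R)$ such that every stopping time with $|X_\tau|\le3R$ on $\{\tau<\infty\}$ satisfies
\[
\E\int_0^\tau k(X_t)\dd t\le C\pi_\tau .
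\]
\end{lemma}

\begin{proof}
Choose a closed unit ball $D$ so far away that, from any point of $D$, the process never enters $\overline B_{3R}$ with probability at least $1/2$. Let $\sigma$ be the first entry time into $D$. The strong Markov property gives $\P(\sigma<\tau)\le2\pi_\tau$.

Take a nonzero smooth $\zeta$ supported in $D$, with $0\le\zeta\le1$. For $y\notin D$ we have $-L\zeta(y)=\int\zeta(z)K(z-y)\dd z\ge ck(y)$. By \eqref{dynkin},
\[
c\,\E\int_0^{\sigma\wedge\tau}k(X_t)\dd t\le\E\,\zeta(X_{\sigma\wedge\tau})\le\P(\sigma<\tau).
\]
Finally, $\E\int_{\sigma\wedge\tau}^\tau k(X_t)\dd t\le\P(\sigma<\tau)\sup Gk$.
\end{proof}

\subsection{Semiconcavity of the index}
Let $\cT$ be the set of stopping times as in Lemma \ref{escape} with $\pi_\tau>0$. It contains $\tau\equiv\infty$ and does not depend on the initial point. For $x\in B_{2R}$, define
\begin{equation}\label{index}
F_\tau(x):=\frac{\varphi(x)-\E\,\varphi(x+X_\tau)}{\pi_\tau},\qquad\gamma(x):=\inf_{\tau\in\cT}F_\tau(x).
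\end{equation}

\begin{proposition}\label{semiconcave}
Under Assumption \ref{assA}, there is $C=C(K,R)$ such that the following hold for any $M\ge C\|\varphi\|_{C^4}$.
\begin{enumerate}
\item $\gamma$ is $M$-Lipschitz and $\gamma-\frac M2|x|^2$ is concave on $B_{2R}$.
\item $\cS_a=\{x\in B_{2R}:\gamma(x)\ge a\}$ for every $a>0$. In particular, $\Gamma_a\subset\{\gamma=a\}$.
\item The map $\varphi\mapsto\gamma$ is Lipschitz from $C_c^4(B_R)$ to $L^\infty(B_{2R})$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{dynkin}, $F_\tau(x)=\pi_\tau^{-1}\E\int_0^\tau L\varphi(x+X_t)\dd t$. The operator $L$ commutes with derivatives, so
\[
|D^jL\varphi(x+y)|\le C\|\varphi\|_{C^4}\,k(y)\qquad\text{for }j\le2,\ x\in B_{2R},\ y\in\R^n.
\]
Lemma \ref{escape} gives $\|F_\tau\|_{C^2(B_{2R})}\le C\|\varphi\|_{C^4}$, uniformly in $\tau\in\cT$. This proves (1). It also proves (3), since $F_\tau$ is linear in $\varphi$.

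Let $x\in B_{2R}$. Stopping when $|X_\tau|>3R$ earns $-a<0$, so redefining $\tau:=\infty$ on that event improves the reward in \eqref{value}. If the resulting stopping time has $\pi_\tau=0$, then $\tau=0$ a.s., by Lemma \ref{escape}. Hence
\begin{equation}\label{wformula}
w_a(x)=\max\Big\{0,\ \sup_{\tau\in\cT}\pi_\tau\big(a-F_\tau(x)\big)\Big\},
\end{equation}
which proves (2).
\end{proof}

By (1), each $x_0\in B_{2R}$ has at least one \emph{supergradient}, that is, a vector $p$ with
\begin{equation}\label{super}
\gamma(x)\le\gamma(x_0)+p\cdot(x-x_0)+\tfrac M2|x-x_0|^2\qquad\text{for all }x\in B_{2R}.
\end{equation}
We call $x_0$ \emph{critical} if \eqref{super} holds with $p=0$. The set $Z$ of critical points in $\overline B_R$ is compact.

\begin{remark}[Connection with entropy regularization]
Consider the model of \cite{DFX} with terminal reward $\varphi$, no running reward, unit discount rate and temperature $\theta$. The derivative of the regularized value in the survival probability $y$ is, up to a constant, the value of stopping with reward $\varphi-a$, where $a=-\theta(1+\log y)$. The regularized free boundary is therefore the graph of $\min\{1,e^{-1-\gamma/\theta}\}$, where $\gamma$ is the index of that model. Thus the entropy fixes a scale on the vertical axis. We use the linear scale, in which semiconcavity is visible.
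\end{remark}

\section{Generic regularity for measurable kernels}\label{sec:A}

\subsection{The main result}

\begin{theorem}\label{thmA}
Under Assumption \ref{assA}, the following hold for $a\in(0,\max\varphi)$.
\begin{enumerate}
\item For every $a$, $\Deg_a\subset Z\cap\{\gamma=a\}$.
\item For almost every $a$, $\cH^{n-1}(\Gamma_a)<\infty$ and, if $n\ge2$, $\cH^{n-2}(\Deg_a)=0$.
\item If $n\le2$, the compact set $\gamma(Z)$ is Lebesgue null, and for $a\notin\gamma(Z)$ every point of $\Gamma_a$ is regular. For $n=2$, $\Gamma_a$ is then a finite union of disjoint closed $C^{1,\alpha}$ curves.
\end{enumerate}
\end{theorem}

\begin{remark}[Admissible obstacles]
Only $(\varphi-a)^+$ matters. The theorem therefore covers every $C^4$ obstacle for which $\{\varphi>0\}$ is bounded and nonempty.
\end{remark}

\subsection{Proof of Theorem \ref{thmA}: degenerate points are critical}
Let $x_0\in\Gamma_a$, so that $\gamma(x_0)=a$. Suppose that $x_0\notin Z$. Then \eqref{super} holds with some $p\ne0$, and we show that $x_0$ is regular.

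\smallbreak\noindent\emph{Step 1 (A ball of fixed size in the continuation region).}
Set $\nu:=-p/|p|$ and $\rho:=\min\{|p|/(2M),R/4\}$. Take $r\in(0,\rho)$ so small that $b:=a-|p|r/4>0$. For $y\in B_\rho(\rho\nu)$ we have $M|y|^2<2M\rho\,y\cdot\nu\le|p|\,y\cdot\nu$. Hence \eqref{super} gives
\[
\gamma\big(x_0+\tfrac r2\nu+y\big)\le a-|p|\,y\cdot\nu-\frac{|p|r}2+M|y|^2+\frac{Mr^2}4<b .
\]
So the ball $B:=x_0+\frac r2\nu+B_\rho(\rho\nu)\subset B_{2R}$ does not meet $\cS_b$. It contains $x_r:=x_0+r\nu$, at distance $r/2$ from $\partial B$.

\smallbreak\noindent\emph{Step 2 (Growth of the solution).}
Let $\tau$ be the first entry time of $x_r+X$ into $\cS_b$. Then $|X_\tau|\le3R$ on $\{\tau<\infty\}$, and $\tau$ is at least the exit time $\tau_B$ of $x_r+X$ from $B$. By Lemma \ref{escape} and Theorem \ref{known}(2),
\[
\pi_\tau\ge c\,\E\int_0^{\tau_B}k(X_t)\dd t\ge c\,\E\tau_B\ge cr^s .
\]
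The constant does not depend on $r$, because the radius of $B$ is fixed. Since $\tau$ is optimal for the obstacle $\varphi-b$, we have $\pi_\tau(b-F_\tau(x_r))=w_b(x_r)\ge0$. Using the same rule for $\varphi-a$ in \eqref{wformula}, we find
\[
w_a(x_r)\ge\pi_\tau\big(a-F_\tau(x_r)\big)\ge\pi_\tau(a-b)\ge c|p|\,r^{1+s}.
\]
This holds for all small $r$, which excludes the degenerate alternative of Theorem \ref{known}. Claim (1) follows.

\subsection{Proof of Theorem \ref{thmA}: size of the critical set}
The following lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{sard}
Let $Z\subset\R^n$ be compact, and let $g:Z\to\R$ satisfy $|g(x)-g(y)|\le M|x-y|^2$. Then, for almost every $a$, the set $g^{-1}(a)$ is $\cH^{n-2}$-null if $n\ge2$, and empty if $n\le2$.
\end{lemma}

If $x,y\in Z$, then \eqref{super} at both points gives $|\gamma(x)-\gamma(y)|\le\frac M2|x-y|^2$. So Lemma \ref{sard} applies to $\gamma|_Z$. Together with claim (1), it proves the assertions on $\Deg_a$ and $\gamma(Z)$. If $\Deg_a=\emptyset$, then $\Gamma_a$ is a compact $C^{1,\alpha}$ hypersurface by Theorem \ref{known}. Finally, the coarea formula gives
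\[
\int_\R\cH^{n-1}\big(\{\gamma=a\}\cap B_R\big)\dd a\le M|B_R|,
\]
so $\cH^{n-1}(\Gamma_a)<\infty$ for almost every $a$. \qed

\section{Generic regularity in every dimension for operators of small order}\label{sec:B}

\subsection{The main result}

\begin{assumption}\label{assB}
Assumption \ref{assA} holds with $R=1$, and in addition:
\begin{enumerate}
\item $K\in C^2(\R^n\setminus\{0\})$, with $|D^jK(h)|\le\Lambda|h|^{-n-2s-j}$ for $j=1,2$;
\item $s\le c_n\lambda/\Lambda$, where $c_n\in(0,1/8]$ is a small constant depending only on $n$.
\end{enumerate}
\end{assumption}

For instance, if $\mu$ is any positive even $C^2$ function on the sphere, then $K(h)=\mu(h/|h|)|h|^{-n-2s}$ is admissible for all small $s$. Homogeneity is not required.

Fix $\chi\in C_c^\infty(B_4)$ with $0\le\chi\le1$ and $\chi=1$ on $B_3$. For $q=(a,p)\in\R\times\R^n$, set
\[
\varphi_q:=\varphi-(a+p\cdot x)\chi,\qquad Q:=\{q:\ a>4|p|,\ \max\varphi_q>0\}.
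\]
The set $Q$ is open and bounded, and $0\in\overline Q$. For $q\in Q$, let $u_q$ solve \eqref{obst} with obstacle $\varphi_q$, and let $w_q:=u_q-\varphi_q$. The contact set lies in $\{\varphi_q>0\}\subset B_1$.

\begin{theorem}\label{thmB}
Under Assumption \ref{assB}, there is a relatively closed set $\mathcal N\subset Q$ such that, for $q\in Q\setminus\mathcal N$, every free boundary point of $u_q$ is regular. The set $\mathcal N$ is a Lipschitz image of a subset of $B_1\subset\R^n$. In particular, $Q\setminus\mathcal N$ is open, dense and of full measure in $Q\subset\R^{n+1}$.
\end{theorem}

To define $\mathcal N$, let $\gamma_p$ be the index of $\varphi^p:=\varphi-(p\cdot x)\chi$, constructed with $R=4$ and with one constant $M$ for all $q\in Q$. Since $(\varphi^p-a)^+=\varphi_q^+$, the results of the previous sections apply to $u_q$. We call $(x,q)$ a \emph{critical pair} if $q=(a,p)\in Q$, $x$ is critical for $\gamma_p$, and $\gamma_p(x)=a$. In that case $w_q(x)=0$ and $x\in B_1$.

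Let $\mathcal N$ be the set of $q$ that belong to a critical pair. It is relatively closed by \eqref{super} and Proposition \ref{semiconcave}(3). By Theorem \ref{thmA}(1), there are no degenerate points when $q\notin\mathcal N$. It remains to prove that
\begin{equation}\label{goal}
|q-q'|\le C_*|x_0-x_0'|\qquad\text{for all critical pairs }(x_0,q),\ (x_0',q').
\end{equation}

\subsection{Preliminary estimates}
Dividing $K$ by $\Lambda$, we assume that $\Lambda=1$. From now on $c,C$ depend only on $n$, while $C_*$ may depend on $K$ and $\varphi$. Define
\begin{equation}\label{kappa}
\kappa(\rho):=\int_{|h|>\rho}K(h)\dd h\ge\frac{c\lambda}s\rho^{-2s}.
\end{equation}
The large factor $\lambda/s$ will absorb all the error terms. For a function $z$, set
\begin{align*}
I_z(x)&:={\rm p.v.}\int_{|h|<|x|/2}\big(z(x)-z(x+h)\big)K(h)\dd h,\\
J_z(x)&:=-\int_{\R^n}z(y)\big(K(y)-x\cdot\nabla K(y)\big)\dd y .
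\end{align*}
The affine function $J_z$ plays the role of the first order Taylor polynomial of $Lz$ at $0$. The next lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{aux}
Under Assumption \ref{assB}, the following hold.
\begin{enumerate}
\item Let $z\in C^{1+s}$ satisfy $|z(y)|\le N|y|^{3/2}$ on $\R^n$. Then $J_z$ is well defined and, for $r=|x|>0$,
\[
\big|Lz(x)-J_z(x)-\kappa(r/2)z(x)-I_z(x)\big|\le CNr^{3/2-2s}.
\]
\item The function $\beta(y):=(1+|y|^2)^{-1/4}$ satisfies $L\beta>0$ on $\{|y|\ge2\}$.
\end{enumerate}
\end{lemma}

We now show that a critical pair satisfies $n+1$ scalar identities.

\begin{lemma}\label{jet}
Let $(x_0,q)$ be a critical pair, and set $w:=w_q(x_0+\cdot)$ and $\psi:=\varphi_q(x_0+\cdot)$. Then
\[
w(y)=O\big(|y|^2\log(1/|y|)\big)\quad\text{as }y\to0,\qquad\text{and}\qquad J_w=-T(L\psi).
\]
\end{lemma}

\begin{proof}
Write $u:=w+\psi$. For $j\ge0$, let $v_j$ be the solution for the obstacle $\varphi^p-a-M4^{-j}$, translated in the same way. Since $x_0$ is critical, $\gamma_p<a+M4^{-j}$ on $B_{2^{-j}}(x_0)$. Proposition \ref{semiconcave}(2) and \eqref{value} give
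\begin{equation}\label{approx}
Lv_j=0\quad\text{in }B_{2^{-j}},\qquad\|v_j-u\|_\infty\le M4^{-j}.
\end{equation}

We sum these approximations as in the dyadic proof of the Schauder estimates \cite{Wa}. Under Assumption \ref{assB}(1), bounded solutions of $Lv=0$ in $B_1$ satisfy $\|v\|_{C^2(B_{1/2})}\le C_*\|v\|_{L^\infty(\R^n)}$, with a constant that is uniform under rescaling of the kernel (see \cite[Section 2.4]{FR24}). So $d_j:=v_{j+1}-v_j$ satisfies $|D^id_j|\le C_*2^{(i-2)j}$ on $B_{2^{-j-2}}$, for $i\le2$. Therefore
\[
|d_j(y)-Td_j(y)|\le
\begin{cases}
C_*|y|^2&\text{if }|y|<2^{-j-2},\\
C_*2^{-j}|y|&\text{otherwise.}
\end{cases}
\]
Summing over $j$, we see that $u=v_0+\sum_jd_j$ differs from the affine function $Tv_0+\sum_jTd_j$ by $O(|y|^2\log(1/|y|))$. Hence $w$ has an expansion of the same form. Its affine part is zero, since $w\ge0$ and $w(0)=0$. This proves the first claim.

The $v_j$ are bounded in $C^{1+s}$ by Theorem \ref{known}. So \eqref{approx} and dominated convergence give $Lu(0)=0$. As $Lw(0)=J_w(0)$, the affine function $A:=J_w+T(L\psi)$ vanishes at $0$.

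By \eqref{value}, $u$ is a supremum of functions with uniformly bounded Hessians. Thus $w$ is semiconvex, and $I_w(x)\le C_*|x|^{2-2s}$. Lemma \ref{aux}(1) now gives, for small $x$,
\[
0\le Lu(x)\le A(x)+C_*|x|^{3/2-2s}.
\]
Since $3/2-2s>1$, this forces $A\equiv0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
We prove \eqref{goal} in four steps. Let $(x_0,q)$ and $(x_0',q')$ be critical pairs, and set
\[
\Psi:=\varphi_q(x_0+\cdot)-\varphi_{q'}(x_0'+\cdot),\qquad U:=u_q(x_0+\cdot)-u_{q'}(x_0'+\cdot),\qquad z:=U-\Psi .
\]
By Lemma \ref{jet},
\begin{equation}\label{zjet}
z(y)=o(|y|^{3/2})\quad\text{as }y\to0,\qquad J_z=-T(L\Psi).
\end{equation}

\smallbreak\noindent\emph{Step 1 (The difference of the obstacles).}
Let $\ell(x):=a-a'+(p-p')\cdot x$. Then
\[
\Psi=-(\ell\chi)(x_0+\cdot)+E,\qquad E:=\varphi_{q'}(x_0+\cdot)-\varphi_{q'}(x_0'+\cdot).
\]
Since $2s<1$ and $\varphi\in C_c^4$, the function $L\varphi_{q'}$ has three bounded derivatives, uniformly in $q'\in Q$. Hence
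\begin{equation}\label{Delta}
\Delta:=|q-q'|+\|E\|_\infty+\|LE\|_{C^2(\R^n)}\le|q-q'|+C_*|x_0-x_0'|.
\end{equation}
For $|x|\le2$, the function $\ell\chi$ is affine on $B_1(x)$. As $K$ is even,
\[
L(\ell\chi)(x)=\kappa(1)\ell(x)-\int_{1<|h|<6}(\ell\chi)(x+h)K(h)\dd h .
\]
It follows that $\Psi$ is supported in $B_5$ and satisfies
\begin{equation}\label{Psi}
\|\Psi\|_\infty\le C\Delta,\qquad\|L\Psi+\kappa(1)\ell(x_0+\cdot)\|_{C^2(B_1)}\le C\Delta .
\end{equation}

\smallbreak\noindent\emph{Step 2 (Decay at infinity).}
By \eqref{value}, $\|U\|_\infty\le\|\Psi\|_\infty$. Both contact sets lie in $B_1$, so $LU=0$ on $\{|y|\ge2\}$. The functions $\pm U-2\|U\|_\infty\beta$ are nonpositive on $\overline B_2$ and vanish at infinity. By Lemma \ref{aux}(2), they cannot have a positive maximum. Thus $|U|\le2\|U\|_\infty\beta$, and
\begin{equation}\label{far}
|z|\le C\Delta\beta\qquad\text{on }\R^n.
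\end{equation}

\smallbreak\noindent\emph{Step 3 (Decay at the origin).}
We claim that
\begin{equation}\label{near}
N:=\sup_{y\ne0}\frac{|z(y)|}{|y|^{3/2}}\le C\Delta .
\end{equation}
Suppose that $N>0$. By \eqref{zjet} and \eqref{far}, $N$ is finite and is attained at some $x\ne0$. If $r:=|x|\ge1$, the claim follows from \eqref{far}.

Let $r<1$, and assume that $z(x)=Nr^{3/2}$; the other sign is symmetric. Then $w_q(x_0+x)>0$, so $Lu_q(x_0+x)=0$. Since $Lu_{q'}\ge0$, we get $Lz(x)\le-L\Psi(x)$. By \eqref{zjet} and \eqref{Psi},
\[
Lz(x)-J_z(x)\le T(L\Psi)(x)-L\Psi(x)\le C\Delta r^2 .
\]
On the other hand, $N|y|^{3/2}$ touches $z$ from above at $x$, so $I_z(x)\ge-CNr^{3/2-2s}$. Lemma \ref{aux}(1) and \eqref{kappa} give
\[
Lz(x)-J_z(x)\ge\Big(\frac{c\lambda}s-C\Big)Nr^{3/2-2s}\ge Nr^{3/2-2s},
\]
provided that $c_n$ is small. The last two displays prove \eqref{near}.

\smallbreak\noindent\emph{Step 4 (Conclusion).}
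Use \eqref{near} on $B_1$ and \eqref{far} outside $B_1$. Since $s\le1/8$, we obtain
\[
|J_z(0)|+|\nabla J_z|\le\int_{\R^n}|z|\,\big(K+|\nabla K|\big)\dd y\le C\Delta .
\]
By \eqref{zjet} and \eqref{Psi}, it follows that $\kappa(1)\big(|\ell(x_0)|+|p-p'|\big)\le C\Delta$. Since $|x_0|<1$, we have $|q-q'|\le2\big(|\ell(x_0)|+|p-p'|\big)$. So \eqref{kappa} and \eqref{Delta} yield
\[
\frac{c\lambda}s|q-q'|\le C|q-q'|+C_*|x_0-x_0'|.
\]
For $c_n$ small, the first term on the right can be absorbed, which proves \eqref{goal}. Hence, on critical pairs, $q$ is a Lipschitz function of $x_0\in B_1$, and its range is $\mathcal N$. \qed

\section{A three-dimensional example}\label{sec:ex}

With discounting, the semiconcavity of the index needs no ellipticity. Let $X$ be any L\'evy process, with generator $-L$. Let $\varphi\in C_b^4$ and $f:=(1+L)\varphi$. For $a\in\R$, the value of stopping with reward $e^{-t}(\varphi-a)$ exceeds $\varphi-a$ by
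\[
w_a(x)=\sup_\tau\E\int_0^\tau e^{-t}\big(a-f(x+X_t)\big)\dd t .
\]
Hence $\{w_a=0\}=\{\gamma\ge a\}$, where
\[
\gamma(x):=\inf_{\tau:\,\P(\tau>0)>0}\frac{\E\int_0^\tau e^{-t}f(x+X_t)\dd t}{\E\int_0^\tau e^{-t}\dd t}.
\]
This is an infimum of averages of translates of $f$, so it is semiconcave. By Lemma \ref{sard}, if $n\le2$, almost no free boundary contains a critical point. At this level of generality, the restriction on $n$ is sharp.

\begin{proposition}\label{example}
There are a compound Poisson process in $\R^3$ and $\varphi\in C_b^\infty(\R^3)$ such that, for every $a$ in a nonempty open interval, $\partial\{w_a=0\}$ contains a critical point of $\gamma$.
\end{proposition}

\begin{proof}
\emph{Step 1 (A function with an interval of critical values).}
Let $\mathcal C\subset[0,1]$ be the Cantor set of points $\sum_{j\ge1}\delta_j\frac35(\frac25)^{j-1}$, with $\delta_j\in\{0,1\}$. At such a point, set $\omega:=\sum_j\delta_j8^{-j}$. On each gap, interpolate by an affine copy of a fixed smooth, strictly increasing step that is flat at both ends.

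A gap of generation $j$ has length $\frac15(\frac25)^{j-1}$ and increment $\frac678^{-j}$. These increments add up to $\omega(1)=1/7$, and $|\omega''|\le C(25/32)^j$ on such a gap. So $\omega$ is $C^2$ and strictly increasing on $[0,1]$, with $\omega'=0$ on $\mathcal C$. Extend it to a function in $C_c^2(-2,2)$, and put
\[
W(y):=\omega(y_1)+2\omega(y_2)+4\omega(y_3).
\]
Then $\nabla W=0$ on $\mathcal C^3$, and $W(\mathcal C^3)=[0,1]$ by expansion in base $8$.

\smallbreak\noindent\emph{Step 2 (The process and the obstacle).}
Label the six points $200e_1,220e_1,\dots,300e_1$ as $z_{i,\pm}$, for $i=1,2,3$. Let the L\'evy measure $\Pi$ be the sum of the images of $m_{i,\pm}(\theta)\dd\theta$ on $[-2,2]$ under the maps $\theta\mapsto z_{i,\pm}\pm\theta e_i$, where
\[
m_{i,-}:=1,\qquad m_{i,+}:=1+\varepsilon2^{i-1}\omega''.
\]
For small $\varepsilon>0$, this is a positive measure of mass $24$. Choose a smooth $f\ge-5$ with
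\[
f(x)=\frac{12+|x|^2}{25}\quad\text{on }B_2,\qquad f(z_{i,\pm}+y)=\pm y_i\quad\text{for }y\in B_4,
\]
and with $f=200$ outside $B_3$ and the balls $B_5(z_{i,\pm})$. Set $\varphi:=(1+L)^{-1}f\in C_b^\infty$.

\smallbreak\noindent\emph{Step 3 (The free boundary).}
The dynamic programming equation reads
\[
25\,w_a(x)=\Big(a-f(x)+\int w_a(x+h)\,\Pi({\rm d}h)\Big)^+ .
\]
For $|a|\le1$ it gives $w_a\le6$, and hence $w_a=0$ where $f=200$. Every jump from $B_4(z_{i,\pm})$ lands in that region, so $w_a=(a-f)^+/25$ on these balls. For $|b|\le2$ we have
\[
\int_{-2}^2(b-\theta)^+\dd\theta=\frac{(b+2)^2}2,\qquad\int_{-2}^2(b-\theta)^+\omega''(\theta)\dd\theta=\omega(b).
\]
Write $\mathbf 1:=(1,1,1)$. For $x\in B_2$ with $|a\pm x_i|\le2$ for all $i$, we obtain
\[
625\,w_a(x)=\Phi(x,a)^+,\qquad\Phi(x,a):=37a+3a^2+\varepsilon W(a\mathbf 1-x).
\]
For every $a<0$ close to $0$, there is $y\in\mathcal C^3\setminus\{\mathbf 1\}$ with $\varepsilon W(y)=-37a-3a^2$. At $x_0:=a\mathbf 1-y$ we have $\Phi=0$, $\nabla_x\Phi=0$ and $\partial_a\Phi>0$. Since $\omega$ is strictly increasing on $[0,1]$, $x_0$ is a free boundary point. Near $x_0$, the index is the implicit function defined by $\Phi(x,\gamma(x))=0$. Hence $\nabla\gamma(x_0)=0$.
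\end{proof}

\begin{remark}
The operator in this example is not of the form \eqref{kernel}. We do not know whether Theorem \ref{thmA}(3) can fail within that class when $n=3$ and $\varphi$ is smooth.
\end{remark}

\appendix

\section{Proof of Lemma \ref{sard}}\label{appA}

Let $Q_j(x)$ be the dyadic cube of side $2^{-j}$ containing $x$. Set $\vartheta_j(x):=4^j\osc_{Z\cap Q_j(x)}g$, where the oscillation over the empty set is $0$. The functions $\vartheta_j$, $j\ge0$, are bounded by $nM$ and vanish outside a fixed bounded set. They tend to $0$ outside $Z$, because $Z$ is closed.

Let $x$ be a Lebesgue density point of $Z$, and fix an integer $m\ge1$. For small $r$, every point of $B_r(x)$ is within distance $r/m$ of $Z$. Given $y,y'\in Z\cap B_r(x)$, divide the segment between them into $m$ equal parts, and move each division point to a nearest point of $Z$. Consecutive points are then at distance at most $4r/m$, so
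\[
|g(y)-g(y')|\le m\cdot M(4r/m)^2=16Mr^2/m .
\]
As $m$ is arbitrary, $\vartheta_j(x)\to0$. Thus $\vartheta_j\to0$ almost everywhere, and $\int\vartheta_j\to0$ by dominated convergence.

Let $N_j(a)$ be the number of dyadic cubes $Q'$ of side $2^{-j}$ that meet $Z$ and satisfy $\inf_{Z\cap Q'}g\le a\le\sup_{Z\cap Q'}g$. These cubes cover $g^{-1}(a)$, and
\[
\int_\R2^{-j(n-2)}N_j(a)\dd a=\int_{\R^n}\vartheta_j\dd x\longrightarrow0 .
\]
By Fatou's lemma, $\liminf_j2^{-j(n-2)}N_j(a)=0$ for almost every $a$. For $n\ge2$, this gives $\cH^{n-2}(g^{-1}(a))=0$. For $n\le2$, it forces $N_j(a)=0$ for some $j$. \qed

\section{Proof of the auxiliary estimates}\label{appB}

Recall that $\Lambda=1$ and $s\le1/8$. All the constants below are therefore uniform in $s$.

\smallbreak\noindent\emph{Proof of Lemma \ref{aux}(1).}
The integral defining $J_z$ converges at infinity because $z$ is bounded, and at the origin because $3/2-2s-1\ge1/4$. The quantity to be estimated equals
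\[
\int_{\R^n}z(y)\Big(K(y)-x\cdot\nabla K(y)-K(y-x)\,1_{\{|y-x|>r/2\}}\Big)\dd y .
\]
On $\{|y|>2r\}$, Taylor's formula bounds the bracket by $Cr^2|y|^{-n-2s-2}$. This region contributes at most
\[
CNr^2\int_{2r}^\infty\rho^{-3/2-2s}\dd\rho\le CNr^{3/2-2s}.
\]
On $\{|y|\le2r\}$, each of the three terms in the bracket is at most $Cr|y|^{-n-2s-1}$ in absolute value. This region contributes at most
\[
CNr\int_0^{2r}\rho^{-1/2-2s}\dd\rho\le CNr^{3/2-2s}.
\]

\smallbreak\noindent\emph{Proof of Lemma \ref{aux}(2).}
For $r=|x|\ge2$, write
\[
L\beta(x)=\kappa(r/2)\beta(x)+I_\beta(x)-\int_{|h|>r/2}\beta(x+h)K(h)\dd h .
\]
Since $|D^2\beta|\le Cr^{-5/2}$ on $B_{r/2}(x)$, we have $|I_\beta(x)|\le Cr^{-1/2-2s}$. The last integral is at most
\[
Cr^{-n-2s}\int_{B_{3r}}|y|^{-1/2}\dd y+C\int_{|h|>2r}|h|^{-1/2-n-2s}\dd h\le Cr^{-1/2-2s}.
\]
By \eqref{kappa}, $L\beta(x)\ge(c\lambda/s-C)r^{-1/2-2s}$, which is positive when $c_n$ is small. \qed

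\begin{thebibliography}{99}
\bibitem{AR} N. Abatangelo and X. Ros-Oton, \emph{Obstacle problems for integro-differential operators: higher regularity of free boundaries}, Adv. Math. 360 (2020).
\bibitem{BE} P. Bank and N. El Karoui, \emph{A stochastic representation theorem with applications to optimization and obstacle problems}, Ann. Probab. 32 (2004).
\bibitem{BFR} B. Barrios, A. Figalli and X. Ros-Oton, \emph{Global regularity for the free boundary in the obstacle problem for the fractional Laplacian}, Amer. J. Math. 140 (2018).
\bibitem{Ba} S. M. Bates, \emph{Toward a precise smoothness hypothesis in Sard's theorem}, Proc. Amer. Math. Soc. 117 (1993).
\bibitem{CRS} L. Caffarelli, X. Ros-Oton and J. Serra, \emph{Obstacle problems for integro-differential operators: regularity of solutions and free boundaries}, Invent. Math. 208 (2017).
\bibitem{CSS} L. Caffarelli, S. Salsa and L. Silvestre, \emph{Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, Invent. Math. 171 (2008).
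\bibitem{CC} M. Carducci and R. Colombo, \emph{Generic regularity of free boundaries in the obstacle problem for the fractional Laplacian}, arXiv:2412.16066.
\bibitem{DFX} J. Dianetti, G. Ferrari and R. Xu, \emph{Exploratory optimal stopping: A singular control formulation}, arXiv:2408.09335.
\bibitem{FR21} X. Fern\'andez-Real and X. Ros-Oton, \emph{Free boundary regularity for almost every solution to the Signorini problem}, Arch. Ration. Mech. Anal. 240 (2021).
\bibitem{FR24} X. Fern\'andez-Real and X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Birkh\"auser, 2024.
\bibitem{FT} X. Fern\'andez-Real and C. Torres-Latorre, \emph{Generic regularity of free boundaries for the thin obstacle problem}, Adv. Math. 433 (2023).
\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020).
\bibitem{GP} N. Garofalo and A. Petrosyan, \emph{Some new monotonicity formulas and the singular set in the lower dimensional obstacle problem}, Invent. Math. 177 (2009).
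\bibitem{Gi} J. C. Gittins, \emph{Bandit processes and dynamic allocation indices}, J. Roy. Statist. Soc. B 41 (1979).
\bibitem{Gr} E. L. Grinberg, \emph{On the smoothness hypothesis in Sard's theorem}, Amer. Math. Monthly 92 (1985).
\bibitem{KM} H. Kaspi and A. Mandelbaum, \emph{L\'evy bandits: multi-armed bandits driven by L\'evy processes}, Ann. Appl. Probab. 5 (1995).
\bibitem{Ki} S. Kim, \emph{Generic regularity for the classical obstacle problem in dimension five}, arXiv:2611.39276.
\bibitem{Mo} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003).
\bibitem{RW} X. Ros-Oton and M. Weidner, \emph{Optimal regularity for nonlocal elliptic equations and free boundary problems}, arXiv:2403.07793.
\bibitem{Sc} D. G. Schaeffer, \emph{An example of generic regularity for a non-linear elliptic equation}, Arch. Ration. Mech. Anal. 57 (1974).
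\bibitem{Wa} X.-J. Wang, \emph{Schauder estimates for elliptic and parabolic equations}, Chinese Ann. Math. Ser. B 27 (2006).
\bibitem{Wh} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. 1 (1935).
\bibitem{Wi} P. Whittle, \emph{Multi-armed bandits and the Gittins index}, J. Roy. Statist. Soc. B 42 (1980).
\end{thebibliography}

\end{document}
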